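\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sHom}{\mathcal Hom}
\newcommand{\sEnd}{\mathcal End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\cone}{cone}

\begin{document}
\title[Crepant categorical resolutions]{Crepant categorical resolutions, Schur functors and triangular matrix algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every quasi-projective Gorenstein scheme over a field of characteristic zero has a weakly crepant categorical resolution, and that the resolution can be chosen to be a Verdier localization. It is built from Schur functors and from triangular matrix algebras whose diagonal entries are structure sheaves of smooth varieties. Three examples illustrate the construction.
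\end{abstract}
\maketitle

\section{Introduction}

Many Gorenstein varieties have no crepant resolution, and Kuznetsov \cite{Ku} proposed a categorical substitute. A \emph{categorical resolution} of a scheme $X$ is a homologically smooth pretriangulated dg category $\cT$ with functors
$$\pi^*:\Perf X\longrightarrow\cT,\qquad \pi_*:\cT\longrightarrow D^b(X)$$
such that $\Hom(\pi^*F,G)\simeq\Hom(F,\pi_*G)$ naturally and $F\to\pi_*\pi^*F$ is invertible. It is \emph{weakly crepant} if there is also a natural isomorphism
$$\Hom(G,\pi^*F)\simeq\Hom(\pi_*G,F).$$
In characteristic zero, Kuznetsov and Lunts \cite{KL} construct categorical resolutions glued from derived categories of smooth varieties, and Efimov \cite{Ef} shows that $\pi_*$ can be made a Verdier localization. These resolutions are in general not weakly crepant.

The existence of weakly crepant resolutions of this geometric kind is known under additional hypotheses. One may assume a suitable Lefschetz decomposition of the exceptional divisor \cite{Ku}, a wonderful resolution \cite{Ab1}, or a non-commutative crepant resolution \cite{VdB}. See also \cite{Ab2} for quotient singularities and \cite{C+,KS} for nodes. To our knowledge the general existence problem has remained open, even for hypersurfaces.

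We solve it here. By Theorem 4.1, \emph{every quasi-projective Gorenstein scheme $X$ in characteristic zero has a weakly crepant categorical resolution for which $\pi_*$ is a Verdier localization}. If $X$ is projective, then $\cT$ is admissible in the derived category of a smooth projective scheme, as in the original definition of \cite{Ku}. The singularities need not be isolated or rational, and $X$ need not be reduced.

The starting point is the method of Chen \cite{Ch}. He views a corner $eRe$ as an open part of a ring $R$, uses that the Schur functor is a Verdier localization, and applies this to triangular matrix rings with a regular diagonal entry. We run the method backwards: the singular algebra is given, and we make it a corner of an algebra which is derived Morita equivalent to a triangular one with \emph{all} diagonal entries regular (Theorem 2.1). This becomes possible after blowing up a smooth ambient variety of $X$, but the blow-ups create a discrepancy. The main step (Theorem 3.3) enlarges the algebra so that the discrepancy lies in an admissible subcategory of the kernel, which can then be discarded.

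\section{Schur functors and triangular matrix algebras}

\subsection{}
We fix a field $K$ of characteristic zero. Varieties are integral and quasi-projective, and $V$ is a smooth variety. We work with $K$-linear stable $\infty$-categories \cite{Lu}, or equivalently with pretriangulated dg categories. Functors are derived unless we say otherwise.

An \emph{algebra over $V$} is an associative algebra $\Lambda$ in the derived $\infty$-category of quasi-coherent sheaves on $V$. It is \emph{finite} if its cohomology is bounded and coherent, and \emph{connective} if $H^j\Lambda=0$ for $j>0$. We write $\Mod\Lambda$ for the category of right modules, $D^b(\Lambda)$ for the modules with bounded coherent cohomology, and $\Perf\Lambda$ for the thick subcategory generated by $\Lambda\otimes\Perf V$. The complex of morphisms over $V$ is denoted by $\sHom$. By Morita theory, a cocomplete $V$-linear category with a compact object $G$ such that $\sHom(G,-)$ is conservative is equivalent to $\Mod\sEnd(G)$.

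An \emph{idempotent} $e$ means a direct summand $P=e\Lambda$ of $\Lambda$. Its \emph{corner} is $e\Lambda e=\sEnd(P)$, and its \emph{Schur functor} is $G\mapsto Ge=\sHom(P,G)$. The left adjoint $-\otimes_{e\Lambda e}P$ is fully faithful, and we use it to regard $\Perf(e\Lambda e)$ as a subcategory of $\Perf\Lambda$. The modules with $Ge=0$ are the modules over the derived quotient
$$\Lambda/e=\cone(\Lambda e\otimes_{e\Lambda e}e\Lambda\to\Lambda),$$
which is the endomorphism algebra of the projection of $\Lambda$ to this subcategory (compare \cite{KY}). If $\Lambda$ is connective, so is $\Lambda/e$, and its zeroth cohomology is the \emph{stable algebra} $\underline\Lambda=H^0\Lambda/(e)$.

Let $\Lambda$ be finite, $g:V\to V_0$ a projective morphism to a smooth variety, and $\Delta\in\Perf\Lambda$. Suppose that the unit identifies $g_*\sEnd(\Delta)$ with the quotient $\cO_D$ of $\cO_{V_0}$, for a smooth closed subvariety $D$. The thick subcategory generated by $\Delta\otimes g^*\Perf V_0$ is then equivalent to $\Perf D$. We call it a \emph{block}. We call $\Lambda$ \emph{regular} if $\Perf\Lambda$ is generated by a finite semiorthogonal sequence of blocks with $g={\rm id}$. In other words, $\Lambda$ is Morita equivalent to a finite triangular matrix algebra with diagonal entries of the form $\cO_D$.

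A \emph{tower} of a finite connective algebra $B$ is a sequence of algebra maps
$$B=B_w\to B_{w-1}\to\cdots\to B_0=0$$
together with integers $0\le k_1\le\dots\le k_w$, such that $B_a$ lies in degrees $\ge-k_a$ and the fibre of $B_a\to B_{a-1}$ is $L_a[k_a]$ for a coherent sheaf $L_a$. Thus $L_a$ is a sub-bimodule of $H^{-k_a}B_a$. Any finite filtrations of the sheaves $H^{-k}B$ by sub-bimodules refine the Postnikov tower to a tower in this sense. Indeed, for $k>0$ the Postnikov maps are square-zero extensions (\cite{Lu}, 7.4.1), which can be pushed out along quotients of $H^{-k}B$.

An ideal $\fp\subseteq H^0B$ is \emph{smooth} if the unit identifies $H^0B/\fp$ with $\cO_D$ for a smooth closed subvariety $D\subseteq V$.

\begin{thm}
Let $B$ be a finite connective algebra with a tower.

{\rm (1)} If the left annihilator in $H^0B$ of each $L_a$ is smooth, then
$$\Gamma=\tau_{\le0}\sEnd_B(B_1\oplus\cdots\oplus B_w)$$
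is a finite connective regular algebra with corner $B$.

{\rm (2)} Suppose only that for each $a$ there is a smooth ideal $\fp_a$ which contains the kernel of $H^0B\to H^0B_a$ and satisfies $\fp_aL_a=0$. Then $B$ is still a corner of a finite connective regular algebra.
\end{thm}

Part (1) is a derived version of Auslander's algebra ${\rm End}(\bigoplus R/{\rm rad}^aR)$ \cite{Au}, and part (2) is modelled on the Auslander orders of \cite{KL,Ef}. Crepancy will require all morphisms into $B$, as in (1).

\subsection{}
We first record two general facts. We use the theorem of Lunts and Schn\"urer (\cite{LS}, Theorem 3.24): a triangular matrix dg category is smooth if and only if its diagonal entries are smooth and its bimodule is perfect.

\begin{lem}
Let $\Lambda$ be finite. A subcategory of $\Perf\Lambda$ generated by a finite semiorthogonal sequence of blocks is admissible. If $\Lambda$ is regular, then $\Perf\Lambda=D^b(\Lambda)$, and this category is smooth.
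\end{lem}

\noindent{\bf Proof.}\quad For a block, the $\cO_D$-modules $g_*\sHom(\Delta,G)$ and $g_*\sHom(G,\Delta)$ have bounded coherent cohomology, hence are perfect. The first gives the right adjoint of the inclusion, and the $\cO_D$-dual of the second gives the left adjoint. A semiorthogonal sequence of admissible subcategories generates an admissible subcategory.

The formula for the right adjoint applies to every $G\in D^b(\Lambda)$. If $\Lambda$ is regular, splitting off the components of $G$ one at a time leaves an object orthogonal to all the blocks, which is zero. So $G$ is perfect. The gluing bimodules are bounded coherent complexes on products of two smooth varieties. They are therefore perfect, and $\Perf\Lambda$ is smooth. \hfill$\blacksquare$

\medskip
The next lemma extends \cite{Ch}, Lemma 2.2, which rests on \cite{Mi}.

\begin{lem}
For a finite connective algebra $\Lambda$, the Schur functor $D^b(\Lambda)\to D^b(e\Lambda e)$ is a Verdier localization.
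\end{lem}

\noindent{\bf Proof.}\quad The Schur functor commutes with truncations. Hence $N_n=\tau_{\ge-n}(N\otimes_{e\Lambda e}P)$ is a bounded lift of $N\in D^b(e\Lambda e)$ for $n\gg0$. If $N=Ge$, the counit induces maps $N_n\to G$ whose cones lie in the kernel. For bounded $H$ and $n\gg0$ we have $\Hom(N_n,H)=\Hom(Ge,He)$. In particular the pro-object $(N_n)$ is left orthogonal to the kernel. So the morphisms from $G$ to $H$ in the quotient are $\varinjlim\Hom(N_n,H)=\Hom(Ge,He)$. \hfill$\blacksquare$

\medskip
\noindent{\bf Proof of Theorem 2.1.}\quad Put $\Gamma(a,b)=\tau_{\le0}\sHom_B(B_a,B_b)$. This complex has bounded coherent cohomology. We compute it in two cases.

Let $b\le a$, and let $I$ be the fibre of $B\to B_a$. As a right $B_a$-module,
$$B_a\otimes_BB_a\simeq B_a\oplus(I\otimes_BB_a)[1].$$
The second summand lies in degrees $<-k_a$, whereas $B_b$ lies in degrees $\ge-k_a$. By adjunction, evaluation at $1$ gives $\Gamma(a,b)\simeq B_b$.

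Next consider the triangle
$$\sHom_B(B_{a-1},B_a)\to\sHom_B(B_a,B_a)\to\sHom_B(L_a[k_a],B_a).$$
The last term lies in degrees $\ge0$, and its $H^0$ is the sheaf of $H^0B$-linear maps $L_a\to H^{-k_a}B_a$. Hence $\Gamma(a-1,a)\to\Gamma(a,a)=B_a$ is bijective on negative cohomology. On $H^0$ it is injective, with image the left annihilator of $L_a$.

(1) Let $P_a$ be the summand of $\Gamma$ belonging to $B_a$, put $P_0=0$, and let $\Delta_a$ be the fibre of $P_a\to P_{a-1}$. The two computations give
$$\sHom(\Delta_a,P_b)=0\quad(b<a),\qquad \sEnd(\Delta_a)\simeq\sHom(\Delta_a,P_a)\simeq H^0B/{\rm ann}\,L_a,$$
and the identity of $\Delta_a$ corresponds to $1$. So the $\Delta_a$ define a semiorthogonal sequence of blocks, which generates $\Perf\Gamma$. The corner at $P_w$ is $B$.

(2) For $a<b$, keep only those local sections $\varphi$ of $H^0\Gamma(a,b)$ for which $\varphi(1)$ lies in the image of $\fp_b\fp_{b-1}\cdots\fp_{a+1}$. For $a\ge b$, keep all sections. We have $\psi\varphi(1)=\psi(1)x$ for any lift $x\in H^0B$ of $\varphi(1)$, so this defines a subalgebra of $H^0\Gamma$. Let $\Gamma'$ be its fibre product with $\Gamma$ over $H^0\Gamma$. Then $\Gamma'(a,b)=B_b$ for $b\le a$, and the cone of $\Gamma'(a-1,a)\to\Gamma'(a,a)$ is $H^0B/\fp_a$. Now argue as in (1). \hfill$\blacksquare$

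\begin{cor}
Let $B$ be finite and connective. If $H^0B$ has smooth ideals $\mathfrak q_1,\dots,\mathfrak q_s$ with nilpotent intersection, then $B$ is a corner of a finite connective regular algebra.
\end{cor}

\noindent{\bf Proof.}\quad Begin the filtration of $H^0B$ with the ideals $\mathfrak q_1\cap\dots\cap\mathfrak q_a$, taking $\fp_a=\mathfrak q_a$. Filter $\bigcap\mathfrak q_a$, and each $H^{-k}B$ with $k>0$, by multiplying on the left by $\mathfrak q_1,\dots,\mathfrak q_s,\mathfrak q_1,\dots$ in turn. These filtrations are finite, and Theorem 2.1(2) applies. \hfill$\blacksquare$

\section{Crepant idempotents and blowing up}

\subsection{}
Let $X$ be a connected quasi-projective Gorenstein scheme. Embed it as a closed subscheme of codimension $c\ge1$ in a smooth variety $M$, and fix a resolution by vector bundles
$$0\to F_c\xrightarrow{d_c}\cdots\to F_1\xrightarrow{d_1}F_0=\cO_M\to\cO_X\to0.$$
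For a morphism $V\to M$, let $A_V$ be the derived pull-back of the algebra $\cO_X$. It is finite and connective.

Since $X$ is Gorenstein, locally $A_V\simeq\sHom_{\cO_V}(A_V,\cO_V)[c]$. So for $N\in D^b(A_V)$ the dual $N^\vee=\sHom_{A_V}(N,A_V)$ is locally $\sHom_{\cO_V}(N,\cO_V)[c]$. Thus $N^\vee$ is bounded, it commutes with pull-back, and it is connective if $N$ has Tor-amplitude in $[-c,0]$ over $\cO_V$.

A pair $(\Lambda,e)$ over $V$ is \emph{crepant} if $e\Lambda e=A_V$ and, with $P=e\Lambda$, the Schur functor induces an isomorphism
\begin{equation}\label{crep}
\sHom_\Lambda(G,P)\simeq\sHom_{A_V}(Ge,A_V)
\end{equation}
for all $G$. It suffices to check this for $G=\Lambda$. Hence finite crepant pairs remain crepant under pull-back.

Call a variety $C$ over $M$ \emph{good} if each ideal of minors of each $d_k$ generates a zero or invertible ideal on $C$. A variety mapping to a good one is good. On a good variety every $d_k$ is locally equivalent to a diagonal matrix. Indeed, one entry divides all the others. After clearing its row and column, the remaining matrix again has principal ideals of minors.

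We use Hironaka's theorems in the following forms \cite{Ko,Wl}. A subvariety of a smooth variety is desingularized by ambient blow-ups with smooth centres lying over its singular locus. A nonzero ideal becomes the ideal of a divisor with simple normal crossing support after blow-ups with smooth centres lying over its zero set.

\begin{lem}
There is a sequence of blow-ups
$$\rho:\widetilde M=M_m\to\cdots\to M_0=M$$
whose centres are smooth, good, of codimension at least two, and lie over $X$, such that $\widetilde M$ is good and $\rho^{-1}(X)_{\rm red}$ is a simple normal crossing divisor.
\end{lem}

\noindent{\bf Proof.}\quad Stratify $X_{\rm red}$ by smooth varieties $T_1,\dots,T_s$ on which the $d_k$ have constant rank, so that each $X_j=T_1\cup\dots\cup T_j$ is closed. Suppose that, after blow-ups with good centres over $X_j$, all irreducible components of the preimage of $X_j$ are good. This is vacuous for $j=0$. It implies that in every later model all subvarieties lying over $X_j$ are good.

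Desingularize the closure of $T_{j+1}$. Then principalize on it the product of the nonzero ideals of minors, performing the same blow-ups in the ambient variety. All these centres lie over $X_j$, so they are good. The closure of $T_{j+1}$ is now good, which proves the hypothesis for $j+1$.

Having reached $j=s$, principalize the product of the nonzero ideals of minors on the ambient variety. Its zero set is the preimage of $X$, so the centres are again good. Centres of codimension one may be omitted. \hfill$\blacksquare$

\begin{lem}
{\rm (1)} Let $C$ be a smooth good variety mapping into $X$, and put $A^k=\tau_{\ge-k}A_C$. Then $\Gamma_C=\tau_{\le0}\sEnd_{A_C}(A^0\oplus\dots\oplus A^c)$ is regular, and it is crepant for the idempotent belonging to $A^c=A_C$. The stable algebra $\underline{\Gamma_C}$ has a nilpotent ideal with quotient $\cO_C^{\times c}$.

{\rm (2)} There is a finite connective regular crepant pair $(\Gamma,e)$ over $\widetilde M$.
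\end{lem}

\noindent{\bf Proof.}\quad For $B=A_V$, the algebra of Theorem 2.1(1) is crepant as soon as all $B_a^\vee$ are connective. So in each case we need a tower with smooth annihilators whose terms have Tor-amplitude in $[-c,0]$.

(1) For $k<c$, the complex $A^k$ is ${\rm coker}\,d_{k+1}\to F_{k-1}\to\dots\to F_0$, formed on $C$. The cokernel has projective dimension at most one by the diagonal form. This gives the bound on the amplitude.

Let $x\in X$ be the image of the generic point of $C$. As $\cO_{X,x}$ has projective dimension $c$ over $\cO_{M,x}$, we have ${\rm Tor}_k(\cO_X,\kappa(x))\ne0$ for $0\le k\le c$. So each layer $H^{-k}A_C$ has positive rank and is faithful over $H^0A_C=\cO_C$. Theorem 2.1(1) applies.

If $\varphi:A^k\to A^l$ is a local morphism with $k<l$, then $\varphi(1)$ annihilates $H^{-l}A_C$, so $\varphi(1)=0$. Hence in $H^0\Gamma_C$ every cycle of off-diagonal entries composes to zero. These entries form a nilpotent ideal, and the diagonal entries are $\cO_C$. The last assertion follows.

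(2) On $\widetilde M$ the complex $F_\bullet$ is generically exact. So $H^{-c}=0$, and $H^{-k}$ is the torsion subsheaf of ${\rm coker}\,d_{k+1}$ for $k<c$. Locally this cokernel is a sum of copies of $\cO$ and of sheaves $\cO/(\mu)$, with $\mu$ a monomial in the equations of the components of $\rho^{-1}(X)$.

Filter $H^{-k}$ by the subsheaves annihilated by $\cO(-W_j)$, where $W_0=0$ and each divisor $W_j$ is obtained from $W_{j-1}$ by adding one component $D$ of $\rho^{-1}(X)$. A suitable finite sequence exhausts $H^{-k}$. By the local form, the $j$-th layer is a vector bundle on $D$, and we omit it if it is zero. The quotients of ${\rm coker}\,d_{k+1}$ by the terms of the filtration have projective dimension at most one. This gives the required tower. \hfill$\blacksquare$

\subsection{}
Let $V$ be a smooth variety over $M$, and let $\sigma:V'\to V$ be the blow-up of a smooth good subvariety $C$ of codimension $r\ge2$ lying over $X$. Write $i:E\to V'$ for the exceptional divisor and $p:E\to C$ for the projection. For a coherent sheaf $\mathcal G$ on $C$ we have
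\begin{equation}\label{van}
p_*p^*\mathcal G=\mathcal G,\qquad p_*\big(p^*\mathcal G(jE)\big)=0\quad(1\le j\le r-1).
\end{equation}

\begin{thm}
Let $(\Lambda,e)$ be a finite connective crepant pair over $V$. There is a finite connective crepant pair $(\Lambda',e)$ over $V'$, having $\sigma^*\Lambda$ as a corner which contains $e$, with the following properties.

{\rm (1)} Some subcategory $\cN'\subseteq\Perf\Lambda'$, generated by a finite semiorthogonal sequence of blocks, contains $P\otimes\cO_E(jE)\otimes\sigma^*\Perf V$ for $1\le j\le r-1$ and satisfies $\Hom(\sigma^*\Perf\Lambda,\cN')=0$.

{\rm (2)} The stable algebra $\underline{\Lambda'}$ is the product of the underived pull-backs of $\underline\Lambda$ to $V'$ and of $\underline{\Gamma_C}$ to $E$.
\end{thm}

The objects listed in (1) generate the extra components in Orlov's blow-up formula \cite{O1} for $A_V$. These are copies of the singular category $\Perf A_C$. The theorem completes each of them to a copy of $\Perf\Gamma_C$.

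For the proof we glue two algebras along their Schur functors. Let $U$ be a smooth variety over $M$, and let $i:W\to U$ be either the identity or the inclusion of a smooth prime divisor. Let $(R,e)$ be a crepant pair over $U$ and $(S,e)$ one over $W$, with $P=eR$ and $P'=eS$. Consider the functors
$$u:\Mod R\to\Mod A_W,\ \ G\mapsto i^!(Ge),\qquad v:\Mod S\to\Mod A_W,\ \ H\mapsto He.$$
They are $U$-linear and preserve limits and colimits. Let $\cP$ be their fibre product, the category of pairs $(G,H)$ with an isomorphism $uG\simeq vH$.

\begin{lem}
The projections from $\cP$ have left adjoints $\alpha:\Mod R\to\cP$ and $\beta:\Mod S\to\cP$. The functor $\alpha$ is fully faithful, $\beta P'\simeq\alpha(P\otimes\cO_W)$, and $\alpha R\oplus\beta S$ is a compact generator over $U$. For perfect $G,H,H'$, and with $H^\dagger=\sHom(H,P')$, we have
\begin{align*}
\sHom(\alpha G,\beta H)&\simeq He\otimes_{A_U}\sHom(G,P),\\
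\sHom(\beta H,\alpha G)&\simeq i^!(Ge)\otimes_{A_W}H^\dagger,\\
\cone\big(\sHom(H,H')\to\sHom(\beta H,\beta H')\big)&\simeq\cone(H'e\to i^!i_*H'e)\otimes_{A_W}H^\dagger .
\end{align*}
The object $\alpha P$ satisfies \eqref{crep}. The kernel of $\sHom(\alpha P,-)$ is $\Mod(R/e)\times\Mod(S/e)$.
\end{lem}

\noindent{\bf Proof.}\quad The left adjoints of $u$ and $v$ are $u_!N=i_*N\otimes_{A_U}P$ and $v_!N=N\otimes_{A_W}P'$, and $vv_!\simeq{\rm id}$. Put
$$\alpha G=(G,\ v_!uG),\qquad \beta H=\big(u_!vH,\ H\sqcup_{v_!vH}v_!uu_!vH\big).$$
Morphisms in $\cP$ are the fibre product of the morphisms between the components. The adjunctions therefore identify the morphisms from $\alpha G$ to $(G_1,H_1)$ with $\sHom(G,G_1)$, and those from $\beta H$ with $\sHom(H,H_1)$. This gives the full faithfulness of $\alpha$ and, since $\sHom(H,v_!N)=N\otimes_{A_W}H^\dagger$, the three formulas.

The projections are jointly conservative and preserve colimits, whence the generator. Both $\beta v_!$ and $\alpha u_!$ are left adjoint to the projection to $\Mod A_W$. Evaluating them at $A_W$ gives $\beta P'\simeq\alpha(P\otimes\cO_W)$.

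The second component $v_!uP$ of $\alpha P$ is $P'$ up to a shift and a line bundle. As $S$ is crepant, $\sHom(H,v_!uP)\simeq\sHom(vH,uP)$. Hence
$$\sHom((G,H),\alpha P)\simeq\sHom(G,P)\simeq\sHom_{A_U}(Ge,A_U),$$
which is \eqref{crep}. Finally, $Ge=0$ forces $He=uG=0$. \hfill$\blacksquare$

\medskip
\noindent{\bf Proof of Theorem 3.3.}\quad Apply Lemma 3.4 with $U=V'$, $W=E$, $R=\sigma^*\Lambda$ and $S=p^*\Gamma_C$, and omit $\alpha$ from the notation. Let $P_k$ be the summand of $S$ belonging to $A^k$, and put $Q_k=\beta P_k$. Then $Q_c=P\otimes\cO_E$.

We have $i^!=i^*(E)[-1]$, and the cone of $N\to i^!i_*N$ is $N(E)[-1]$. So the formulas of the lemma read
\begin{align}
\sHom(R,Q_k)&\simeq i_*p^*\big(A^k\otimes_{A_C}e\Lambda|_C\big),\label{h1}\\
\sHom(Q_k,R)&\simeq i_*p^*\big(\Lambda e|_C\otimes_{A_C}(A^k)^\vee\big)(E)[-1],\label{h2}\\
\cone\big(\sHom(P_k,P_l)\to\sHom(Q_k,Q_l)\big)&\simeq i_*p^*\big(A^l\otimes_{A_C}(A^k)^\vee\big)(E)[-1].\label{h3}
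\end{align}
The three tensor products are connective with coherent cohomology, but may be unbounded below. We pass to a connective generator and then truncate.

\smallskip
\emph{A connective generator.} For $0\le k<c$, let $N_k$ be the fibre of $P\to Q_c\to Q_k$. Put $\Lambda^\infty=\sEnd(R\oplus N_0\oplus\dots\oplus N_{c-1})$, so that $\cP=\Mod\Lambda^\infty$. We claim that $\Lambda^\infty$ is connective.

By \eqref{h1}, $\sHom(R,P)\to\sHom(R,Q_k)$ is a map of connective complexes which is surjective on $H^0$. So $\sHom(R,N_k)$ is connective. By \eqref{h2}, $\sHom(Q_k,R)$ lies in degrees $\le1$, so $\sHom(N_k,R)$ is connective.

The complexes $\sHom(Q_k,P)$ and $\sHom(Q_k,Q_l)$ also lie in degrees $\le1$. By \eqref{h2} and \eqref{h3}, the map between their first cohomology sheaves is a twisted pull-back of the surjection
$$H^0\big((A^k)^\vee\big)\longrightarrow H^0\big(A^l\otimes_{A_C}(A^k)^\vee\big)$$
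induced by $A_C\to A^l$. Thus $\sHom(Q_k,N_l)$ lies in degrees $\le1$. Since $\sHom(P,N_l)$ is connective, so is $\sHom(N_k,N_l)$. This proves the claim.

\smallskip
\emph{Truncation.} The complexes $\sHom(P,N_k)$ and $\sHom(N_k,P)$ are bounded, because $A^k$ and $(A^k)^\vee$ are. Put $\Lambda'=\tau_{\ge-n}\Lambda^\infty$ with $n\gg0$. This finite connective algebra still has the corner $R$. Morphisms to and from $P$ are unchanged, so it is crepant.

Project the generator to the kernel described in Lemma 3.4. Then $R$ goes to $(R/e,0)$, and $\bigoplus N_k$ goes to $(0,S/e)[-1]$. Hence $\Lambda^\infty/e\simeq R/e\times S/e$. Since $H^0\Lambda'=H^0\Lambda^\infty$, this proves (2).

We keep the names $R$ and $Q_k$ for the induced $\Lambda'$-modules, and write $\sHom'$ for morphisms over $\Lambda'$. For perfect modules, the fibre $J(G,G')$ of $\sHom(G,G')\to\sHom'(G,G')$ is exact in both variables. It vanishes if either variable is $P$. Therefore
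$$J(R,Q_k)\simeq(\tau_{<-n}\sHom(R,N_k))[1],\qquad J(Q_k,Q_l)\simeq\tau_{<-n}\sHom(N_k,N_l).$$
Since morphisms to and from $P$ are bounded, the triangles $N_k\to P\to Q_k$ identify these fibres, for $n\gg0$, with truncations of $\sHom(R,Q_k)$ and $\sHom(Q_k,Q_l)$. Consequently
$$\sHom'(R,Q_k)=\tau_{\ge-n-1}\sHom(R,Q_k),\qquad \sHom'(Q_k,Q_l)=\tau_{\ge-n}\sHom(Q_k,Q_l).$$
As $p$ is flat and $S$ is bounded, \eqref{h1} and \eqref{h3} give:
\begin{itemize}
\item[(a)] the cohomology sheaves of $\sHom'(R,Q_k)$ have the form $i_*p^*\mathcal G$;
\item[(b)] those of the cone of $\sHom(P_k,P_l)\to\sHom'(Q_k,Q_l)$ have the form $i_*p^*\mathcal G(E)$.
\end{itemize}

\smallskip
\emph{The blocks.} Put $Q=Q_0\oplus\dots\oplus Q_c$. For $1\le j\le r-1$, let $\cN'_j$ be the thick subcategory generated by $Q(jE)\otimes\sigma^*\Perf V$. By (b) and \eqref{van}, the algebra map $\Gamma_C\to\sigma_*\sEnd_{\Lambda'}(Q)$ is an isomorphism. So $\cN'_j\simeq\Perf\Gamma_C$, and it is generated by semiorthogonal blocks by Lemma 3.2(1).

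For $j<j'$, both $j'-j$ and $j'-j+1$ lie between $1$ and $r-1$. Hence (b) and \eqref{van} give $\Hom(\cN'_j,\cN'_{j'})=0$. Likewise (a) and \eqref{van} give $\Hom(\sigma^*\Perf\Lambda,\cN'_j)=0$. The subcategory $\cN'$ generated by the $\cN'_j$ satisfies (1). \hfill$\blacksquare$

\section{Applications and examples}

\subsection{}
We can now prove the result announced in the introduction.

\begin{thm}
Every quasi-projective Gorenstein scheme $X$ over $K$ has a weakly crepant categorical resolution $(\cT,\pi^*,\pi_*)$ with the following properties.

{\rm (1)} The category $\cT$ is admissible in a smooth category which has a semiorthogonal decomposition into derived categories of smooth varieties, each projective over $X$.

{\rm (2)} The functor $\pi_*$ is a Verdier localization.

{\rm (3)} If $X$ is projective, then $\cT$ is admissible in the derived category of a smooth projective scheme.
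\end{thm}

\noindent{\bf Proof.}\quad We may assume that $X$ is connected. Choose $M$ as in 3.1, projective if $X$ is, and take the blow-ups of Lemma 3.1.

\smallskip
\emph{Step 1: the discrepancy.} Starting from $\Lambda_0=A_M$, Theorem 3.3 gives crepant pairs $(\Lambda_a,e)$ over $M_a$. Pull-back along a blow-up is fully faithful, by the projection formula. So we have a chain of fully faithful functors
$$\Perf X=\Perf\Lambda_0\to\Perf\Lambda_1\to\cdots\to\Perf\Lambda_m,$$
whose composite we call $\pi^*$. Let $\cN$ be generated by the images of the subcategories $\cN'$ from all the steps. By Theorem 3.3(1), it is generated by a semiorthogonal sequence of blocks, and
\begin{equation}\label{orth}
\Hom(\pi^*\Perf X,\cN)=0.
\end{equation}

Let $\omega_a=\omega_{M_a/M}$ and $\omega=\omega_m$. At each step, $\omega_{a+1}=\sigma^*\omega_a((r-1)E)$. So the cone of $\cO\to\omega$ is an iterated extension of pull-backs of the sheaves $\sigma^*\omega_a\otimes\cO_E(jE)$, with $1\le j\le r-1$. By Theorem 3.3(1) again,
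\begin{equation}\label{disc}
\cone(\pi^*F\to\pi^*F\otimes\omega)\in\cN
\end{equation}
whenever $F$ is restricted from $\Perf M$. These objects generate $\Perf X$ as a thick subcategory, so \eqref{disc} holds for all perfect $F$.

\smallskip
\emph{Step 2: a regular corner.} Apply Lemma 3.4 with $U=W=\widetilde M$, $R=\Lambda_m$, and $S=\Gamma$ from Lemma 3.2(2). Now $\beta$ is fully faithful as well, and all the complexes in that lemma are connective. Let $\Lambda$ be the truncation in degrees $\ge-n$ of $\sEnd(\alpha\Lambda_m\oplus\beta((1-e)\Gamma))$.

For $n\gg0$, this is a finite connective crepant algebra with corners $\Lambda_m$ and $\Gamma=f\Lambda f$, both containing $e$. As before, $\underline\Lambda=\underline{\Lambda_m}\times\underline\Gamma$.

\smallskip
\emph{Step 3: the other diagonal entry.} Put $\Theta=\Lambda/f$. By Lemma 2.2, $\Lambda f$ is a perfect $\Gamma$-module. Hence $\Theta$ is a perfect $\Lambda$-module, and so a finite connective algebra. The modules $f\Lambda$ and $\Theta$ generate, and $\sHom(f\Lambda,\Theta)=0$. Thus $\Lambda$ is Morita equivalent to
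$$\begin{pmatrix}\Gamma&L\\0&\Theta\end{pmatrix},\qquad L=\sHom(\Theta,f\Lambda).$$
Since $\Theta e=0$, crepancy gives $eL=\sHom(\Theta,P)=0$.

We have $H^0\Theta=\underline{\Lambda_m}$. By Theorem 3.3(2) and Lemma 3.2(1), this algebra has a nilpotent ideal whose quotient is a product of structure sheaves of effective divisors supported in $\rho^{-1}(X)$. The reduced components of these divisors are smooth. So Corollary 2.4 gives a finite connective regular algebra $\widetilde\Theta$ with $\varepsilon\widetilde\Theta\varepsilon=\Theta$. For $n'\gg0$ put
$$\widetilde L=\tau_{\ge-n'}(L\otimes_\Theta\varepsilon\widetilde\Theta),\qquad T=\begin{pmatrix}\Gamma&\widetilde L\\0&\widetilde\Theta\end{pmatrix}.$$
The truncation is a bimodule because both algebras are connective. Schur functors commute with truncation, so $\widetilde L\varepsilon=L$ and $e\widetilde L=0$.

The first equality embeds $\Perf\Lambda$ in $\Perf T$, linearly over $\widetilde M$. The second shows that both sides of \eqref{crep} vanish on the summand of $T$ belonging to $\widetilde\Theta$. As $\Gamma$ is crepant, so is $T$. Moreover $T$ is regular, since its diagonal entries are. Every algebra in the construction is supported over $X$, so the varieties of its blocks are projective over $X$.

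\smallskip
\emph{Step 4: the resolution.} For $G\in\Perf T$ put $\pi_*G=\rho_*(Ge)$, an object of $D^b(A_M)=D^b(X)$. Since $\pi^*F=\rho^*F\otimes_{A_{\widetilde M}}P$, we have $\Hom(\pi^*F,G)\simeq\Hom(F,\pi_*G)$ and $\pi_*\pi^*\simeq{\rm id}$.

By Lemma 2.2, $\Perf T$ is smooth and $\cN$ is admissible in it. Define
$$\cT=\{G\in\Perf T\mid\Hom(G,\cN)=0\}.$$
This is a semiorthogonal component of a smooth category, so it is smooth. It is admissible: mutation through a block preserves blocks, and in any case it is the orthogonal of an admissible $M$-linear subcategory in the regular category $\Perf T$, as explained below. By \eqref{orth} it contains $\pi^*\Perf X$. For $G\in\cT$ and $F\in\Perf X$ we have natural isomorphisms
$$\Hom(G,\pi^*F)\simeq\Hom(G,\pi^*F\otimes\omega)\simeq\Hom_{A_{\widetilde M}}(Ge,\rho^*F\otimes\omega)\simeq\Hom(\pi_*G,F).$$
The first comes from \eqref{disc}. The second is \eqref{crep}, extended from $A_{\widetilde M}$ to all perfect modules. The third is Grothendieck duality for $\rho$, applied to modules over $A_M$. So the resolution is weakly crepant.

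For admissibility, the inclusion of $\cT$ has a right adjoint by construction, and we need a left adjoint. The regularity of $T$ and of $T^{\rm op}$ makes both $\sHom_T(-,T)$ and $\sHom_{\cO}(-,\omega)$ dualities between $\Perf T$ and $\Perf T^{\rm op}$. Their composite is an autoequivalence $\nu$ satisfying
$$\rho_*\sHom(H,\nu G)\simeq\sHom_{\cO_M}(\rho_*\sHom(G,H),\cO_M).$$
Since $\cN$ is stable under tensoring with $\Perf M$, it follows that $\cT$ is also the right orthogonal of the admissible subcategory $\nu^{-1}\cN$. This gives the left adjoint and proves (1).

On $\Perf T$, the functor $\pi_*$ is the composite
$$\Perf T\to\Perf\Gamma=D^b(\Gamma)\to D^b(A_{\widetilde M})\to D^b(X).$$
The first and last functors have fully faithful left adjoints, so they are localizations. The middle one is a localization by Lemma 2.3. Since $\pi_*\cN=0$ by \eqref{orth}, and $\cT\simeq\Perf T/\cN$, we obtain (2).

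If $M$ is projective, then $\Perf T$ is proper. By Orlov's theorem (\cite{O2}, Theorem 4.15), a proper gluing of admissible subcategories of derived categories of smooth projective schemes is again such a subcategory. This proves (3). \hfill$\blacksquare$

\medskip
For the singularity category $D_{\rm sg}(X)=D^b(X)/\Perf X$ we obtain the following description.

\begin{cor}
The subcategories $\pi^*\Perf X$ and $\mathcal K=\ker\pi_*$ of $\cT$ are orthogonal in both directions, and
$$D_{\rm sg}(X)\simeq\cT/(\pi^*\Perf X\oplus\mathcal K).$$
If $X$ is projective of pure dimension $d$, the Serre functor of $\cT$ preserves $\mathcal K$ and sends $\pi^*F$ to $\pi^*(F\otimes\omega_X)[d]$.
\end{cor}

\noindent{\bf Proof.}\quad The two adjunctions give the orthogonality, and Theorem 4.1(2) gives the quotient. By Serre duality on $X$ and crepancy, $\Hom(\pi^*F,G)$ is naturally dual to $\Hom(G,\pi^*(F\otimes\omega_X)[d])$. The remaining assertions follow. \hfill$\blacksquare$

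\begin{rem}
The resolution is usually far from minimal, and it may have extra components over the smooth locus of $X$. We do not claim that it is strongly crepant in the sense of \cite{Ku}.
\end{rem}

\subsection{}
We describe the construction for three hypersurfaces.

\begin{exm}
(1) Let $X={\rm Spec}\,K[x]/(x^n)\subset\mathbb A^1$. No blow-up is needed, so $\cN=0$. The tower is $B_a=K[x]/(x^a)$, and $\cT$ is the bounded derived category of the Auslander algebra. Crepancy says that $e\Gamma$ is both projective and injective.

(2) Let $X\subset\mathbb A^s$ be given by $x_1\cdots x_s=0$. Again $\cN=0$, and we may take $B_a=K[x_1,\dots,x_s]/(x_1\cdots x_a)$. Then $\cT=\Perf({\rm End}(\bigoplus B_a))$ has one block for each coordinate hyperplane.

(3) Let $X\subset\mathbb A^r$, $r\ge3$, be the cone over a smooth hypersurface of degree $d\ge2$. It suffices to blow up the origin $C$. The algebra $\Gamma$ has one block for the strict transform of $X$ and $d$ blocks $\Perf\mathbb P^{r-1}$. The algebra $A_C$ is the exterior algebra on a generator of degree $-1$, and $\Gamma_C$ has two blocks $\Perf K$. So the discarded category $\cN$ is generated by $2(r-1)$ exceptional objects. No relation between $d$ and $r$ is needed.
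\end{exm}

\end{document}
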